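\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\jap}[1]{\langle #1\rangle}

\title{An entropy inequality for rarefied gas flow between two plates:
Exponential relaxation for all data of finite entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a rarefied gas between two parallel plates of equal temperature.
The flow is modeled by the Boltzmann equation for hard spheres, cutoff hard potentials or cutoff Maxwell molecules.
At the plates we impose Maxwell's reflection law with any positive accommodation coefficient.
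We prove that every plane initial state of finite relative entropy generates a renormalized solution whose relative entropy decays exponentially fast.
The rate does not depend on the initial state, and the prefactor depends on it only through its entropy.
No smallness, boundedness or higher moment is assumed.
The result follows from a time-integrated form of the entropy inequality conjectured by Cercignani.
The proof uses exponential weights along the characteristics and a new estimate for the optical depth.
\end{abstract}

\section*{Introduction}
A gas that is enclosed by walls of constant temperature is expected to reach thermal equilibrium quickly, whatever its initial state.
For the Boltzmann equation, the natural measure for the distance to equilibrium is the relative entropy $H$, and the theory of DiPerna and Lions \cite{DL1,DL2} provides a global solution whenever $H$ is initially finite.
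It is a long-standing problem to obtain a rate of convergence in this generality.

Cercignani \cite{C82} conjectured that the entropy production is bounded below by a multiple of $H$, which would give exponential decay.
At a fixed time this inequality is false, even in the spatially homogeneous case, see \cite{BC} and the survey \cite{DMV}.
In the inhomogeneous case the collisions also produce no entropy at any local Maxwellian.

We show that for plane flows between two plates a linear inequality does hold, if the production is integrated over a time interval and the contribution of the walls is included (Theorem~\ref{thm:ineq}).
The constants depend on the solution only through a bound for the initial entropy.
As a consequence, every initial state of finite relative entropy generates a solution with
\[
H(t)\le C\,H(0)\,e^{-\lambda t},
\]
where $\lambda>0$ depends only on the collision kernel and on the accommodation coefficient (Theorem~\ref{thm:decay}).
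The same bound holds for every solution with integrable collision terms that obeys the $H$-theorem from almost every time.

For large weak solutions, convergence to equilibrium without a rate is shown in \cite{Des} and, for diffuse reflection, in \cite{AN97}.
Rates far from equilibrium are derived in \cite{DV,V09,GMM} under the assumption that the solution satisfies strong a priori bounds uniformly in time.
Exponential decay in bounded domains is proved in \cite{Guo,BG} for small perturbations, and in \cite{DW} for bounded data that are close to equilibrium in an integral norm.
Plane flows with large data are studied in \cite{C95,CI,C05,BCP} with the interaction functional of Bony \cite{Bony}.
We use this functional, together with Cercignani's observation that it controls the collision rate when it is combined with the entropy production.
The use of the entropy production together with characteristics of bounded optical depth goes back to the work of Arkeryd and Nouri on stationary problems, see \cite{AN00}.

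To our knowledge, no exponential rate was known for a spatially inhomogeneous problem in the whole class of data with finite entropy.
The specific difficulty of this class is that the entropy can be carried by arbitrarily little mass, for example by thin, dense and cold layers.
Estimates in the mean do not see such layers.
Our main new tool states that at most times \emph{every} point of the slab is connected with the walls by many lines of bounded optical depth.
Along these lines thermal particles reach the layers, and the products of their collisions return to the walls, where they produce entropy.

The model is introduced in Sections~\ref{sec:model} and~\ref{sec:wall}.
Section~\ref{sec:inter} contains the entropy balance and two interaction bounds, and Section~\ref{sec:exist} recalls the existence theory.
The optical depth is estimated in Section~\ref{sec:depth}.
Moderate values of the density are treated in Section~\ref{sec:mod} and large values in Section~\ref{sec:large}.
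In Section~\ref{sec:decay} we combine these estimates and prove the two main theorems.

\section{The Boltzmann equation in a slab}\label{sec:model}
Let $F(t,x,v)\ge0$ denote the density of particles at the time $t\ge0$ with position $x\in(0,1)$ and velocity $v\in\R^3$.
It is governed by
\begin{equation}\label{boltz}
\partial_tF+v_1\partial_xF=Q:=Q^+-Q^-,
\end{equation}
where
\[
Q^+=\iint B\,F'F'_*\,d\sigma\,dv_*,\qquad Q^-=\nu F,\qquad \nu=\iint B\,F_*\,d\sigma\,dv_* .
\]
Here $d\sigma$ is the uniform probability measure on the unit sphere.
The symbols $F_*$, $F'$, $F'_*$ denote the values of $F(t,x,\cdot)$ at $v_*$ and at
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\,\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\,\sigma .
\]
We assume that
\begin{equation}\label{kernel}
B=|v-v_*|^\gamma\,b\Big(\sigma\cdot\frac{v-v_*}{|v-v_*|}\Big),\qquad 0\le\gamma\le1,\qquad 0<b_0\le b\le b_1 .
\end{equation}
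Hard spheres correspond to $\gamma=1$ with constant $b$, and cutoff Maxwell molecules to $\gamma=0$.
There is no truncation at small or large velocities.

By scaling we take the total mass and the wall temperature equal to one, so the Knudsen number is contained in $b$.
The equilibrium is $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$.
We write
\[
g=F/M,\qquad \jap v=(1+|v|^2)^{1/2},\qquad m(t,x)=\int\jap wF(t,x,w)\,dw .
\]
Due to \eqref{kernel} we have
\begin{equation}\label{num}
\nu(t,x,v)\le C\jap v\,m(t,x).
\end{equation}

\subsection{The equation along the characteristics}
On a characteristic $t\mapsto(t,x_0+tv_1,v)$, equation \eqref{boltz} takes the form
\begin{equation}\label{char}
\frac{d}{dt}\,g=\frac{Q^+}{M}-\nu g .
\end{equation}
For a given $T>0$, a \emph{chord} is a characteristic segment that runs from one wall to the other within the time interval $[0,T]$.
We parameterize the chords $\ell$ by their velocity $v$ and their starting time $s$, and use the measure $d\ell=|v_1|M\,ds\,dv$.
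The final time may be used in place of $s$.
For $f\ge0$, a change of variables gives
\begin{equation}\label{fubini}
\int\Big(\int_\ell f\,dt\Big)\,d\ell=\iiint fM\,dv\,dx\,dt,
\end{equation}
where the integral on the right is taken over the union of the chords.
We call $\int_\ell\nu\,dt$ the \emph{optical depth} of $\ell$.

\section{The wall conditions}\label{sec:wall}
At the wall $x=k\in\{0,1\}$, the set $\Sigma_k$ of outgoing velocities is $\{v_1<0\}$ for $k=0$ and $\{v_1>0\}$ for $k=1$.
Define
\[
a_k(t)=\sqrt{2\pi}\int_{\Sigma_k}|v_1|\,F(t,k,v)\,dv .
\]
Let an accommodation coefficient $\alpha\in(0,1]$ be given.
With $\bar v=(-v_1,v_2,v_3)$, Maxwell's reflection law reads
\begin{equation}\label{wall}
g(t,k,v)=(1-\alpha)\,g(t,k,\bar v)+\alpha\,a_k(t),\qquad v\notin\Sigma_k .
\end{equation}
It implies that the net mass flux through each wall is zero.
For $\alpha=1$ it is the diffuse reflection law.

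\begin{definition}
A \emph{solution} is a function $F\ge0$ with the following properties.
It is weakly continuous in time with values in $L^1((0,1)\times\R^3)$, has mass one and has locally bounded energy.
On bounded time intervals, $Q^\pm$ are integrable along almost every characteristic, up to the walls, and \eqref{char} holds in integrated form.
The boundary values satisfy $a_k<\infty$ and \eqref{wall} almost everywhere.
\end{definition}

Renormalized solutions have these properties, see \cite{DL1,Mis}.
We always work with a fixed Borel representative of $F$.

\section{The entropy balance and two interaction bounds}\label{sec:inter}
Let $h(z)=z\log z-z+1$.
The relative entropy, the entropy production of the collisions and the entropy production of the walls (the Darroz\`es--Guiraud information) are
\begin{align*}
H(t)&=\iint M\,h(g)\,dv\,dx,\\
D(t)&=\frac14\iiiint B\,(FF_*-F'F'_*)\log\frac{FF_*}{F'F'_*}\,d\sigma\,dv_*\,dv\,dx,\\
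E(t)&=\sum_{k=0,1}\int_{\Sigma_k}|v_1|M\,a_k\,h(g/a_k)\,dv .
\end{align*}
The entropy inequality from the time $s$ is
\begin{equation}\label{entropy}
H(t)+\int_s^t(D+\alpha E)\,dt'\le H(s)\qquad\text{for all }t\ge s .
\end{equation}
We use the elementary inequalities
\begin{equation}\label{elem}
(\sqrt z-1)^2\le h(z)\le(z-1)^2,\qquad pz\le h(z)+e^p-1\quad(p\in\R).
\end{equation}
The last one, with $p=|v|^2/4$ and with $p=\jap v$, gives
\begin{equation}\label{energy}
\iint\jap v^2F\,dv\,dx\le C(1+H),\qquad m\le C+\int M\,h(g)\,dv .
\end{equation}
If a set $S$ has the measure $\mu$ with respect to $M\,dv\,dx$, the choice $p=\log(1+1/\mu)$ gives
\begin{equation}\label{ui}
\iint_SF\,dv\,dx\le\frac{1+H}{\log(1+1/\mu)} .
\end{equation}

For given numbers $T,L>0$ we consider the following two bounds.
\begin{itemize}
\item[\textbf{(I1)}] For all $r>0$ we have $\int_0^T I(t,r)\,dt\le Lr$, where
\[
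I(t,r)=\iint_{|x-y|\le r}\iint(v_1-w_1)^2F(t,x,v)F(t,y,w)\,dv\,dw\,dx\,dy .
\]
\item[\textbf{(I2)}] There is a measure $\Lambda\ge0$ on $[0,T]$ of mass at most $L$ such that for $0\le t_1\le t_2\le T$ and all smooth functions of the form $\psi(t,x,v)=\psi_0(x-tv_1,v)$ we have
\[
\Big|\Big[\iint\psi F\,dv\,dx\Big]_{t_1}^{t_2}\Big|\le\Lambda([t_1,t_2])\sup_{[t_1,t_2]\times\R\times\R^3}\big(|\psi|+|\nabla_v^2\psi|\big).
\]
\end{itemize}
The first bound says that nearby particles rarely have different normal velocities.
The second says that on most short time intervals $F$ is weakly close to a free flow.
The next lemma is a version of the estimates of Bony \cite{Bony} and Cercignani \cite{C95,C05}.

\begin{lemma}\label{lem:bony}
Let $F$ be a solution for the kernel $\vartheta B$, where $\vartheta\in[0,1]$ is a function of $t$, $x$ and $|v|^2+|v_*|^2$.
Assume that $\jap vQ^\pm$ are integrable on bounded time intervals, that $H(0)<\infty$ and that \eqref{entropy} holds for $s=0$, with $Q^\pm$ and $D$ formed with $\vartheta B$.
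Then for all $T>0$ the bounds \textup{(I1)} and \textup{(I2)} hold with
\begin{equation}\label{L}
L=C_0\,(1+H(0))\,(1+T),
\end{equation}
where $C_0$ depends only on $B$ and $\alpha$.
\end{lemma}

\begin{proof}
In this proof $L$ denotes various numbers of the form \eqref{L}.
Let $\rho$, $q$ and $\Pi$ be the integrals of $F$, $v_1F$ and $v_1^2F$ with respect to $v$.
The wall pressures are $P_k(t)=\int v_1^2F(t,k,v)\,dv$.
We multiply \eqref{boltz} by $xv_1$ and by $(1-x)v_1$ and integrate.
With \eqref{energy} this yields $\int_0^T(P_0+P_1)\,dt\le L$.

By \eqref{elem} we have $a_k\le2g+2a_kh(g/a_k)$.
Integration against $|v_1|M$ over the outgoing velocities with $|v_1|\ge1$ gives $a_k\le C(P_k+E)$.
Hence
\begin{equation}\label{flux}
\int_0^T(a_0+a_1)\,dt\le L .
\end{equation}
After extension by zero, the moments satisfy $\partial_t\rho+\partial_xq=0$ and $\partial_tq+\partial_x\Pi=P_0\delta_0-P_1\delta_1$ on the real line.
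Fix a smooth bounded nondecreasing function $\chi$ with $\chi'\ge1$ on $[-1,1]$.
Then
\begin{multline*}
\frac d{dt}\iint\chi\Big(\frac{y-x}r\Big)\big[q(x)\rho(y)-\rho(x)q(y)\big]\,dx\,dy\\
=-\frac1r\iint\chi'\Big(\frac{y-x}r\Big)\big[\Pi(x)\rho(y)-2q(x)q(y)+\rho(x)\Pi(y)\big]\,dx\,dy+O(P_0+P_1).
\end{multline*}
The last bracket equals $\iint(v_1-w_1)^2F(t,x,v)F(t,y,w)\,dv\,dw$, and the functional on the left is bounded by $C(1+H(0))$.
This proves (I1).
Let $z=v-v_*$.
For $r\to0$, Fatou's lemma gives
\begin{equation}\label{bony}
\int_0^T\!\!\iiint z_1^2\,FF_*\,dv_*\,dv\,dx\,dt\le L .
\end{equation}

Next we estimate
\[
Y(t)=\iiiint\vartheta B\,\min\{1,|z|^2\}\,FF_*\,d\sigma\,dv_*\,dv\,dx .
\]
At the cost of the factor $2b_1/b_0$ we can restrict the integral to $|\sigma_1|\ge1/2$.
On this set we have $|v'-v'_*|\le2|v'_1-v'_{*1}|$.
We insert
\[
FF_*\le2F'F'_*+3\,(FF_*-F'F'_*)\log\frac{FF_*}{F'F'_*}
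\]
and exchange the primed and unprimed velocities in the first term.
Since $|z|^\gamma\min\{1,|z|^2\}\le|z|^2$, the first term is then controlled by \eqref{bony}.
The second is controlled by \eqref{entropy}.
Thus $\int_0^TY\,dt\le L$.

The pairs $(v,v_*)$ and $(v',v'_*)$ have the same midpoint, so
\[
|\psi'+\psi'_*-\psi-\psi_*|\le C\min\{1,|z|^2\}\,\sup(|\psi|+|\nabla_v^2\psi|).
\]
We multiply \eqref{boltz} by $\psi$ and integrate.
The wall terms are at most $C(a_0+a_1)\sup|\psi|$.
With \eqref{flux} we obtain (I2) for $d\Lambda=C(Y+a_0+a_1)\,dt$.
\end{proof}

\begin{definition}
A solution with $H(0)<\infty$ is \emph{admissible} if \eqref{entropy} holds for $s=0$ and if, for all $T>0$, the bounds (I1) and (I2) hold with the constant \eqref{L}.
\end{definition}

\section{An existence result}\label{sec:exist}
We use the existence theorem of DiPerna and Lions \cite{DL1,DL2}, extended to the wall condition \eqref{wall} by Mischler \cite{Mis}.
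For the entropy inequality with the wall term see also \cite{MS}.
We need it in the following form.

Let $F_0\ge0$ have mass one and finite relative entropy.
Truncate $F_0/M$ between $1/n$ and $n$ and normalize the mass.
Let $F^n$ be the solution with this initial state for the kernel $\vartheta_nB$, where
\[
\vartheta_n=\Big(1+\frac1n\int F^n\,dv\Big)^{-1}\,\mathbf 1_{\{|v|^2+|v_*|^2\le n\}} .
\]
These regularized problems are uniquely solvable, their collision terms are integrable with all weights, and their solutions satisfy the entropy inequality.
The theorem asserts that, along a subsequence, $F^n(t)$ converges weakly in $L^1$ for every $t$ to a renormalized solution $F(t)$ of \eqref{boltz}, \eqref{wall} that satisfies \eqref{entropy} for $s=0$.

In \cite{Mis,MS} the spatial domain is a smooth bounded set.
The proof is the same for the flat domain $(0,1)\times\mathbb T^2$.
For plane data the functions $F^n$ do not depend on the tangential variables, by uniqueness, and hence neither does $F$.

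\begin{theorem}\label{thm:exist}
For every $F_0\ge0$ with mass one and finite relative entropy there is an admissible renormalized solution with $F(0)=F_0$.
\end{theorem}

\begin{proof}
Lemma~\ref{lem:bony} applies to $F^n$, and the initial entropies converge to that of $F_0$.
The integrand in (I1) is nonnegative and $F^n(t)\otimes F^n(t)$ converges weakly, so (I1) passes to the limit by lower semicontinuity.
Let $\Lambda$ be a weak limit of a subsequence of the measures $\Lambda^n$ from (I2).
Along this subsequence we have $\limsup\Lambda^n([t_1,t_2])\le\Lambda([t_1,t_2])$.
Hence (I2) passes to the limit as well.
\end{proof}

\section{An estimate for the optical depth}\label{sec:depth}
In Sections~\ref{sec:depth}--\ref{sec:large} we fix a number $\eta\ge1$ and consider an admissible solution with $H(0)\le\eta$ on a time interval $[0,T]$.
Unless stated otherwise, constants depend only on $B$, $\alpha$, $\eta$ and $T$.
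The time $T$ is chosen in Section~\ref{sec:mod} in terms of $B$ and $\eta$.

We extend $m$ by zero outside $[0,T]\times(0,1)$ and define
\[
\tau(t,x,c)=\int_\R m(t+s,x+cs)\,ds,\qquad \mathcal C_U=\{c\in\R:\ U/100\le|c|\le4U\}.
\]
It is essential that the following lemma holds for all $x$, and not only outside a small set.

\begin{lemma}\label{lem:depth}
There are a constant $K$ and a set $\mathcal T\subset[0,T]$ with $|[0,T]\setminus\mathcal T|\le1/4$ such that for all $t\in\mathcal T$, all $x\in(0,1)$ and all $U\ge1$ we have
\[
\big|\{c\in\mathcal C_U:\ U\,\tau(t,x,c)>K\}\big|\le U/100 .
\]
\end{lemma}

\begin{proof}
For $j\ge1$ define
\[
r_j=2^{-2^j},\qquad \delta_j=2^{-j}/1200,\qquad J_j=\{s:\ r_{j+1}<|s|\le r_j\}.
\]
Note that $\int_{J_j}ds/|s|\le2^{j+1}$.
Let $\mathcal T$ be the set of times $t$ with
\begin{equation}\label{goodt}
\Lambda([t-r,t+r])\le C_1r\quad\text{for all }r>0,\qquad I(t,2r_j)\le C_12^jr_j\quad\text{for all }j\ge1 .
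\end{equation}
By the Hardy--Littlewood maximal inequality, (I1) and Chebyshev's inequality, its complement has measure at most $1/4$ if $C_1$ is large enough.
Fix $t\in\mathcal T$, $x$ and $U$.

\emph{Step 1: The exceptional directions.}
Let $\mu_j$ be the restriction of $F(t,y,w)\,dw\,dy$ to $|y-x|\le r_j$.
By \eqref{ui}, its mass satisfies $|\mu_j|\le C2^{-j}$.
Let $u_j$ be a median of $w_1$ under $\mu_j$, and let $n_j=\mu_j(\{|w_1-u_j|>\delta_j\})$.
Each of the sets $\{w_1\le u_j\}$ and $\{w_1\ge u_j\}$ has mass at least $|\mu_j|/2\ge n_j/2$.
Hence $\frac12n_j^2\delta_j^2\le I(t,2r_j)$.
Since $r_j$ decays doubly exponentially, \eqref{goodt} implies $n_j\le C8^{-j}$.
Define
\[
N=\bigcup_{j\ge1}\,[u_j-3\delta_j,\,u_j+3\delta_j],\qquad\text{so that }|N|\le1/200 .
\]
We claim that
\begin{equation}\label{claim}
\int_{\mathcal C_U\setminus N}\tau(t,x,c)\,dc\le C
\end{equation}
with $C$ independent of $t$, $x$ and $U$.
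By Chebyshev's inequality this implies the assertion with $K=200\,C$.

\emph{Step 2: Reduction to the time $t$.}
Choose smooth functions $0\le\chi_j\le1$ that equal one on $\mathcal C_U\setminus N$, are supported in
\[
\{c:\ U/200\le|c|\le5U,\ |c-u_j|\ge2\delta_j\}
\]
and satisfy $\|\chi_j\|_{C^2}\le C4^j$.
In \eqref{claim} we substitute $y=x+cs$.
By \eqref{energy}, the values $|s|>r_1$ contribute at most $C$.
The remaining part is bounded by
\begin{equation}\label{blocks}
\sum_{j\ge1}\int_{J_j}\iint\chi_j\Big(\frac{y-x}s\Big)\jap wF(t+s,y,w)\,dw\,dy\,\frac{ds}{|s|},
\end{equation}
where only those $s$ with $t+s\in[0,T]$ occur.
In the $j$-th term we replace $\jap w$ by $\omega_j(w)=\jap w/(1+4^{-j}\jap w)$.
Since $0\le\jap w-\omega_j\le4^{-j}\jap w^2$, the total error is at most $C\sum_j2^{-j}$.

Now we apply (I2) between the times $t$ and $t+s$ to the function
\[
\psi(t',y,w)=\chi_j\Big(\frac{y+(t+s-t')w_1-x}{s}\Big)\,\omega_j(w).
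\]
On this time interval $|t+s-t'|\le|s|$, hence $|\psi|+|\nabla_w^2\psi|\le C16^j$.
Due to \eqref{goodt}, the total error in \eqref{blocks} is at most $C\sum_j16^jr_j$.
It remains to bound
\begin{equation}\label{frozen}
\iint\jap wF(t,y,w)\sum_{j\ge1}\int_{J_j}\chi_j\Big(w_1+\frac{y-x}s\Big)\frac{ds}{|s|}\,dw\,dy .
\end{equation}

\emph{Step 3: Summation over the scales.}
For $y\ne x$ the map $s\mapsto c=w_1+(y-x)/s$ is injective, and $ds/|s|=dc/|c-w_1|$.
So the part of the sum in \eqref{frozen} where $|c-w_1|\ge1$ is at most
\[
\int_{\{U/200\le|c|\le5U,\ |c-w_1|\ge1\}}\frac{dc}{|c-w_1|}\le4000\,\jap w .
\]
Indeed, if $U\ge400|w_1|$ we have $|c-w_1|\ge U/400$, and otherwise the domain has length at most $4000|w_1|$.
By \eqref{energy}, this part contributes at most $C$.

If $s\in J_j$ and $|c-w_1|<1$, then $|y-x|\le r_j$.
If moreover $|w_1-u_j|\le\delta_j$, then $|c-w_1|\ge\delta_j$ on the support of $\chi_j$, and this part of the $j$-th integral is at most $2\log(1/\delta_j)\le Cj$.
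For the other $w$ it is at most $2^{j+1}$.
By the Cauchy--Schwarz inequality and \eqref{energy}, the contribution to \eqref{frozen} is at most
\[
C\sum_{j\ge1}\big(j\,|\mu_j|^{1/2}+2^jn_j^{1/2}\big)\le C .
\]
This proves \eqref{claim}.
\end{proof}

\section{An $L^2$--estimate for the moderate values}\label{sec:mod}
In this section we show that a small entropy production forces $g$ and the wall densities to be close to one constant.
We use the notation
\[
\cD=\int_0^T(D+\alpha E)\,dt,\qquad G=\min\{g,3\},\qquad A_k=\min\{a_k,3\}.
\]

\begin{lemma}\label{lem:mod}
There are constants $R\ge102$ and $\varepsilon_0>0$ such that the following holds with $T=2R+1$.
For every $\zeta>0$ there is a constant $C_\zeta$ such that, if
\begin{equation}\label{eps}
\varepsilon:=C_\zeta\,\cD+\zeta\,H(0)\le\varepsilon_0,
\end{equation}
then there is a number $\bar g\in[1/2,2]$ with
\begin{equation}\label{mod}
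\sum_{k=0,1}\int_0^{T-2}|A_k-\bar g|^2\,dt+\int_R^{R+1}\!\!\iint M\min\{|g-\bar g|,1\}^2\,dv\,dx\,dt\le\varepsilon .
\end{equation}
\end{lemma}

\begin{proof}
Let $\cV=\{v:\ |v|\le R,\ |v_1|\ge1/R\}$.
The conditions on $R$ appear in Steps 3 and 4 and involve only $B$ and $\eta$.
For a parameter $n\ge1$ let $\varepsilon'=n\cD+H(0)/n$.
We show that if $\varepsilon'$ is small enough, the left-hand side of \eqref{mod} is at most $C\varepsilon'$, where $C\ge1$ and the smallness threshold do not depend on $n$.
The lemma follows with $n=\max\{1,C/\zeta\}$ and $C_\zeta=Cn$.

\emph{Step 1: The oscillation along the chords.}
Define
\[
d(t,x,v)=\iint B\,\big(\sqrt{F'F'_*}-\sqrt{FF_*}\big)^2\,d\sigma\,dv_* .
\]
Then $\iint d\,dv\,dx\le D$, and the Cauchy--Schwarz inequality gives $|Q|\le d+2\sqrt{\nu Fd}$.
The derivative of $G$ along a characteristic vanishes where $g>3$.
Hence
\[
\Big|\frac{dG}{dt}\Big|\le\frac dM+2\sqrt{\frac{3\nu d}M}.
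\]
Since $0\le G\le3$, for almost every chord we obtain
\begin{equation}\label{osc}
(\operatorname{osc}_\ell G)^2\le C\Big(1+\int_\ell\nu\,dt\Big)\int_\ell\frac dM\,dt .
\end{equation}

In this proof we only consider chords with $|v|\le R$.
Let $\mathsf h(t,x)=\int Mh(g)\,dv$.
By \eqref{num} and \eqref{energy} we have $\nu\le C(1+\mathsf h)$ on these chords.
By \eqref{fubini} and \eqref{entropy}, the chords with $\int_\ell\mathsf h\,dt>n$ have measure at most $TH(0)/n$.
On them we use $\operatorname{osc}_\ell G\le3$, and on the others we use \eqref{osc}.
This yields $\int(\operatorname{osc}_\ell G)^2\,d\ell\le C\varepsilon'$.

At the final point of a chord, \eqref{elem} gives
\[
|G-A_k|^2\le12\,(\sqrt g-\sqrt{a_k})^2\le12\,a_kh(g/a_k).
\]
At the starting point, by \eqref{wall}, the value of $g$ lies between $a_k$ and the outgoing value at $\bar v$.
So the same bound holds with this outgoing value on the right.
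Let $o_\ell$ be the diameter of the set that consists of the values of $G$ on $\ell$ and the values of $A_k$ at the two ends of $\ell$.
By the definition of $E$ we have shown that
\begin{equation}\label{ol}
\int o_\ell^2\,d\ell\le C\varepsilon' .
\end{equation}

\emph{Step 2: The wall densities.}
Consider the chords with $|v_1|,|v_2|,|v_3|\le1$.
A chord that starts at the time $s$ ends at $s'=s+1/|v_1|$, so $|v_1|\ge1/T$.
In the variables $(s,s')$, inequality \eqref{ol} gives
\[
\iint_{\{0\le s\le s'-1\le T-1\}}|A_k(s)-A_{1-k}(s')|^2\,ds\,ds'\le C\varepsilon',\qquad k=0,1 .
\]
Let $c_k\in[0,3]$ be the mean of $A_{1-k}$ over $[T-1,T]$.
Then $\int_0^{T-2}|A_k-c_k|^2\,dt\le C\varepsilon'$.
With $s\in[0,1]$ and $s'\in[2,3]$ we also get $|c_0-c_1|^2\le C\varepsilon'$.
For $\bar g=c_0$ this bounds the first term in \eqref{mod}.

Each point of $[R,R+1]\times(0,1)\times\cV$ lies on a chord that starts at a time in $[0,R+1]$.
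Thus \eqref{ol} and \eqref{fubini} imply
\begin{equation}\label{onV}
\int_R^{R+1}\!\!\int_0^1\!\int_{\cV}M\,|G-\bar g|^2\,dv\,dx\,dt\le C\varepsilon' .
\end{equation}

\emph{Step 3: The size of $\bar g$.}
We equip $[R,R+1]\times(0,1)\times\R^3$ with the probability measure $M\,dv\,dx\,dt$.
As in \eqref{ui}, there is $\mu\in(0,1/10]$, depending only on $\eta$, such that the integral of $F$ over any set of measure at most $\mu$ is at most $1/10$.
We choose $R$ so large that $\int_{\R^3\setminus\cV}M\,dv\le\mu/2$.

Let $S$ be the set where $v\notin\cV$ or $|G-\bar g|>1/10$.
For small $\varepsilon'$ it has measure at most $\mu$, due to \eqref{onV}.
Since the mass is one, we get $1\ge\frac9{10}(\bar g-\frac1{10})$, and so $\bar g\le2$.
Then $g=G\le\bar g+\frac1{10}$ outside $S$, and so $1\le\bar g+\frac15$.
Hence $\bar g\in[1/2,2]$.

\emph{Step 4: The remaining velocities.}
Let $f=\min\{|g-\bar g|,1\}$, so that $f\le|G-\bar g|$.
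With an absolute constant $C$ we have
\begin{equation}\label{four}
f\le C\big(|\sqrt{gg_*}-\sqrt{g'g'_*}|+f_*+f'+f'_*\big).
\end{equation}
This is trivial if one of $f_*$, $f'$, $f'_*$ exceeds $1/4$.
Otherwise $g_*,g',g'_*\in[1/4,9/4]$, and $\sqrt{g_*}\,|\sqrt g-\sqrt{\bar g}|$ is bounded by the right-hand side, which gives \eqref{four}.

We average \eqref{four} with the weight $|v-v_*|^\gamma M_*\,d\sigma\,dv_*$, whose total mass is bounded below uniformly in $v$.
With a constant $C_B$ that depends only on $B$ we obtain
\[
f\le C_B\sqrt{d/M}+C_B\,\mathcal Kf,\qquad \mathcal Kf=\iint|v-v_*|^\gamma M_*\,(f_*+f'+f'_*)\,d\sigma\,dv_* .
\]
The operator $\mathcal K$ is the sum of the two integral operators in the linearized collision operator.
Both are compact on $L^2(M\,dv)$ by Grad's theorem \cite{Grad}.
Therefore the norm of $\mathbf 1_{\R^3\setminus\cV}\,\mathcal K$ tends to zero as $R\to\infty$.
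We choose $R$ so large that it is at most $1/(2C_B)$.
In the norm of $L^2(M\,dv)$ this yields
\[
\|f\|\le\|\mathbf 1_\cV f\|+C_B\Big(\int d\,dv\Big)^{1/2}+\frac12\|f\| .
\]
We absorb the last term, take squares and integrate in $(t,x)$.
With \eqref{onV} this bounds the second term in \eqref{mod}.
\end{proof}

\section{An estimate with exponential weights for the large values}\label{sec:large}
Lemma~\ref{lem:mod} does not control the entropy on the set where $g$ is large.
For this we use Lemma~\ref{lem:depth} twice: for the particles that come from the walls, and for the collision products that return to them.

\begin{lemma}\label{lem:large}
There are constants $\varepsilon_1\in(0,\varepsilon_0]$, $\Gamma\ge3$ and $C$, which do not depend on $\zeta$, with the following property.
If the number $\varepsilon$ in \eqref{eps} is at most $\varepsilon_1$, there is a set $\cG\subset[R,R+1]$ with $|\cG|\ge1/2$ and
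\begin{equation}\label{large}
\int_\cG\iint_{\{g>\Gamma\}}F\log g\,dv\,dx\,dt\le C\,\cD .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: Free velocities.}
Let $Z$ be the set of times in $[0,T-2]$ at which $a_0$ or $a_1$ lies outside $[1/4,3]$.
Due to \eqref{mod} we have $|Z|\le16\varepsilon$.
Let $\cG$ be the set of $t\in\mathcal T\cap[R,R+1]$ with
\[
|Z\cap[t-r,t+r]|\le10^{-6}\,r\qquad\text{for all }r>0 .
\]
By the maximal inequality, $|\cG|\ge1/2$ if $\varepsilon_1$ is small enough.

Let $t\in\cG$, $x\in(0,1)$ and $U\ge1$.
The line through $(t,x)$ with the speed $c\in\mathcal C_U$ meets the wall $k$ at the time $t+(k-x)/c$.
This time lies in $[0,T-2]$, because $R\ge102$, and its distance from $t$ is at most $100|k-x|/U$.
As a function of $c$ it is injective, with a derivative of modulus at least $|k-x|/(16U^2)$.
So the speeds $c\in\mathcal C_U$ for which one of the two times belongs to $Z$ have measure at most $3200\cdot10^{-6}\,U\le U/100$.

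By \eqref{num}, there is a constant $K_1$ such that the optical depth of the chord through $(t,x,v)$ is at most $K_1$ whenever $|v|\le4U$ and $U\tau(t,x,v_1)\le K$.
We call a chord \emph{free} if its optical depth is at most $K_1$ and both its end times lie in $[0,T-2]\setminus Z$.
We call $v$ free at $(t,x)$ if $(t,x,v)$ lies on a free chord.

We discard the speeds above, those from Lemma~\ref{lem:depth} and those with $|c|<U/100$.
This gives a set $N_U=N_U(t,x)\subset\R$ such that
\begin{equation}\label{free}
|N_U|\le U/25,\qquad\text{and every }v\text{ with }|v|\le4U,\ v_1\notin N_U\text{ is free at }(t,x).
\end{equation}

\emph{Step 2: Estimates on the free chords.}
At the starting point of a free chord we have $g\ge\alpha/4$, due to \eqref{wall}.
Hence \eqref{char} implies
\begin{equation}\label{lower}
g\ge\kappa:=\frac\alpha4\,e^{-K_1}\qquad\text{on almost every free chord.}
\end{equation}
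Let $t_+$ be the final time of such a chord and $k$ the wall where it ends.
We introduce the weighted density
\[
\tilde g(t)=g(t)\exp\Big(-\int_t^{t_+}\nu\,dt'\Big).
\]
It satisfies $\tilde g\ge e^{-K_1}g$ and, by \eqref{char}, $\frac d{dt}\tilde g\ge e^{-K_1}Q^+/M$.
Define
\[
\beta(z)=\int_0^z\log^+\frac y3\,dy,\qquad \Phi(t,x,v)=\mathbf 1_{\{v\text{ is free at }(t,x)\}}\,\log^+\frac{e^{-K_1}g}3 .
\]
For $0<a\le3$ we have $\beta(z)\le\int_a^z\log(y/a)\,dy=a\,h(z/a)$.
Since $a_k(t_+)\le3$, we obtain
\[
e^{-K_1}\int_\ell\Phi\,\frac{Q^+}M\,dt\le\int_\ell\frac d{dt}\beta(\tilde g)\,dt\le\beta(g(t_+))\le a_k\,h(g/a_k)\big|_{t_+}.
\]
We integrate over the free chords.
With \eqref{fubini} this yields
\begin{equation}\label{gain}
\int_0^T\!\!\iint Q^+\Phi\,dv\,dx\,dt\le e^{K_1}\int_0^TE\,dt .
\end{equation}

\emph{Step 3: Collisions with thermal particles.}
Define $\Gamma$ by
\[
\log\Gamma=\max\{4\log(1/\kappa),\ 16(K_1+\log3)\}.
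\]
Let $t\in\cG$ and $x\in(0,1)$, and let $v_*$ be a velocity with $\xi:=\log g_*>\log\Gamma$.
Let $W$ be the set of free velocities $v$ with $|v|\le2$ and $|v-v_*|\ge1$.
By \eqref{free} with $U=1$ we have $|W|\ge\frac{28\pi}3-\frac{4\pi}{25}\ge1$.

For $v\in W$ let $U=|v-v_*|$.
Then $B\ge b_0$ and $|v'|,|v'_*|\le|v|+U\le3U$.
Under $d\sigma$, each of $v'_1$ and $v'_{*1}$ is uniformly distributed on an interval of length $U$.
Due to \eqref{free}, both $v'$ and $v'_*$ are free for a set of $\sigma$ of measure at least $1/2$.
For these $v$ and $\sigma$ we distinguish two cases.

If $\log\frac{gg_*}{g'g'_*}\ge\xi/2$, then
\[
(FF_*-F'F'_*)\log\frac{FF_*}{F'F'_*}\ge\frac\xi4\,FF_* .
\]
Otherwise \eqref{lower} gives $\log g'+\log g'_*\ge\xi/2+\log\kappa\ge\xi/4$.
Then one of the two logarithms is at least $\xi/8$, and hence $\Phi'+\Phi'_*\ge\xi/16$.
In both cases
\[
\xi\,FF_*\le4\,(FF_*-F'F'_*)\log\frac{FF_*}{F'F'_*}+16\,FF_*\,(\Phi'+\Phi'_*).
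\]

We multiply by $B$ and integrate over these $\sigma$, $v$ and $v_*$, and over $x$.
On the left we use $F\ge\kappa M$ on $W$.
On the right we extend the integrals to all collisions and exchange the primed and unprimed velocities in the last term.
For almost every $t\in\cG$ this gives
\[
\iint_{\{g>\Gamma\}}F\log g\,dv\,dx\le C\,D(t)+C\iint Q^+\Phi\,dv\,dx .
\]
Now \eqref{gain} implies \eqref{large}.
\end{proof}

\section{Exponential decay of the relative entropy}\label{sec:decay}
The following theorem contains our inequality between the relative entropy and its production.

\begin{theorem}\label{thm:ineq}
Let $B$ satisfy \eqref{kernel}, and let $\alpha\in(0,1]$ and $\eta\ge1$ be given.
There are numbers $T>1$ and $C_*\ge1$, depending only on $B$, $\alpha$ and $\eta$, such that every admissible solution with $H(0)\le\eta$ satisfies
\begin{equation}\label{main}
H(t)\le C_*\int_0^T(D+\alpha E)\,dt'+\frac14H(0)
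\end{equation}
for all $t$ in a subset of $[1,T]$ of positive measure.
\end{theorem}

\begin{remark}
If \eqref{entropy} holds with equality for $s=0$, then \eqref{main} gives
\[
H(0)\le\frac43\,(C_*+1)\int_0^T(D+\alpha E)\,dt .
\]
This is Cercignani's inequality, integrated in time and with the wall term included.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
Let $T$ be as in Lemma~\ref{lem:mod}, and assume first that $\varepsilon\le\varepsilon_1$.
Since $F$ has mass one, we have
\[
\iint M\,\bar g\,h(g/\bar g)\,dv\,dx=H+\bar g-1-\log\bar g\ge H .
\]
For $g\le\Gamma$, inequality \eqref{elem} gives $\bar g\,h(g/\bar g)\le2\Gamma^2\min\{|g-\bar g|,1\}^2$.
For $g>\Gamma$ we have $\bar g\,h(g/\bar g)\le2g\log g$.
Thus \eqref{mod} and \eqref{large} imply
\begin{equation}\label{mean}
\frac1{|\cG|}\int_\cG H\,dt\le C_2\,(\varepsilon+\cD)=C_2(C_\zeta+1)\,\cD+C_2\,\zeta\,H(0),
\end{equation}
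where $C_2$ does not depend on $\zeta$.

Now we fix $\zeta$ such that $C_2\zeta\le1/4$ and $\zeta\eta\le\varepsilon_1/2$.
If $C_\zeta\cD\le\varepsilon_1/2$, then $\varepsilon\le\varepsilon_1$, and \eqref{mean} yields the assertion.
Otherwise we have $H(t)\le\eta\le2\eta\,C_\zeta\,\cD/\varepsilon_1$ for all $t$.
\end{proof}

Our result about the relaxation to equilibrium reads as follows.

\begin{theorem}\label{thm:decay}
Let $B$ satisfy \eqref{kernel} and let $\alpha\in(0,1]$.
There is a number $\lambda>0$, depending only on $B$ and $\alpha$, and for each $\eta\ge1$ there is a number $C_\eta$, depending only on $B$, $\alpha$ and $\eta$, with the following property.
Let $F_0\ge0$ have mass one and relative entropy $H(0)\le\eta$.
\begin{itemize}
\item[\textup{(a)}] There is a global renormalized solution of \eqref{boltz}, \eqref{wall} with $F(0)=F_0$ that satisfies \eqref{entropy} for $s=0$ and
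\begin{equation}\label{decay}
\frac12\,\|F(t)-M\|_{L^1}^2\le H(t)\le C_\eta\,H(0)\,e^{-\lambda t}\qquad\text{for all }t\ge0 .
\end{equation}
\item[\textup{(b)}] Inequality \eqref{decay} holds for every solution with $F(0)=F_0$ for which $\jap vQ^\pm$ are integrable on bounded time intervals and \eqref{entropy} holds for $s=0$ and for almost every $s>0$.
\end{itemize}
\end{theorem}

\begin{remark}
In (b) the constants do not depend on the size of the integrals of $\jap vQ^\pm$.
In (a) we do not claim that every renormalized solution satisfies \eqref{decay}.
Uniqueness is not known in this class (for non-uniqueness on the three-dimensional torus see \cite{OAI}), and the existence theory provides \eqref{entropy} only for $s=0$.

The assumption $\alpha>0$ cannot be omitted.
For $\alpha=0$, every isotropic solution of the homogeneous equation solves \eqref{boltz}, \eqref{wall}.
For Maxwell molecules such solutions can converge arbitrarily slowly, see \cite{Bob,CL}.
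\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
The first inequality in \eqref{decay} is Pinsker's inequality.
Let $T=T_\eta$ and $C_*$ be as in Theorem~\ref{thm:ineq} and define $\theta_\eta=1-1/(4C_*)$.
Consider an admissible solution with $H(0)\le\eta$.
If $\cD\le H(0)/(4C_*)$, then \eqref{main} gives $H(t)\le H(0)/2$ on a subset of $[1,T_\eta]$ of positive measure.
Otherwise \eqref{entropy} gives $H(t)\le\theta_\eta H(0)$ for all $t\ge T_\eta$.
In both cases
\begin{equation}\label{step}
H(t)\le\theta_\eta\,H(0)\quad\text{on a subset of }[1,T_\eta+1]\text{ of positive measure.}
\end{equation}

We construct times $0=t_0<t_1<\dots$ inductively.
Given $t_n$, let $\eta_n=1$ if $H(t_n)\le1$ and $\eta_n=\eta$ otherwise.

For (a) we apply Theorem~\ref{thm:exist} with the initial state $F(t_n)$.
We follow the resulting admissible solution up to a time $t_{n+1}$ given by \eqref{step}.
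The pieces fit together continuously in time, so they form a global renormalized solution.
By adding their entropy inequalities we see that it satisfies \eqref{entropy} for every $s=t_n$.

For (b), Lemma~\ref{lem:bony} with $\vartheta=1$ shows that $F(s+\cdot)$ is admissible for $s=0$ and for almost every $s$.
Since the set in \eqref{step} has positive measure, we can choose each $t_{n+1}$ among these times.

In both cases we have
\[
1\le t_{n+1}-t_n\le T_{\eta_n}+1,\qquad H(t_{n+1})\le\theta_{\eta_n}H(t_n),\qquad H(t)\le H(t_n)\ \text{ for }t\ge t_n .
\]
After at most $1+\log\eta/|\log\theta_\eta|$ steps we have $H(t_n)\le1$, and from then on $\eta_n=1$.
This yields \eqref{decay} with $\lambda=|\log\theta_1|/(T_1+1)$.
\end{proof}

\section{Conclusion}
For plane flows between two partially diffuse plates, we have bounded the relative entropy linearly by the entropy that is produced in a time interval of fixed length.
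This gives exponential relaxation from every initial state of finite relative entropy, at a rate that is independent of that state.
The proof uses exponential weights along the characteristics to transfer the entropy of concentrated parts of the gas to the walls.

The plane geometry enters mainly through the interaction bounds and the resulting estimate for the optical depth.
In higher dimensions a set of very small mass can be optically thick, so this estimate has no direct counterpart.
Our results do not cover that case, nor the case of plates with different temperatures.

\end{document}
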